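\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\Rm}{\operatorname{Rm}}

\begin{document}

\title[Flexibility of Lyapunov exponents of geodesic flows]{Flexibility of Lyapunov exponents of geodesic flows in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $n$, any list $\xi_1>\dots>\xi_{n-1}>0$ is the positive Lyapunov spectrum of the Liouville measure for the geodesic flow of a closed negatively curved manifold. We introduce a transversality condition for plane fields along unstable leaves, which gives continuity of the exponents without domination or pinching.
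\end{abstract}
\maketitle

\section{Introduction}

This paper is about the values that the Lyapunov exponents of a geodesic flow can take. Katok's flexibility program predicts that dynamical invariants take all the values which are not excluded by some general restriction. For negatively curved surfaces, Erchenko and Katok \cite{EK} confirmed this for the metric and topological entropies. For conservative Anosov diffeomorphisms of tori, Bochi, Katok and Rodriguez Hertz \cite{BKR} realized every list of distinct nonzero numbers with zero sum as a Lyapunov spectrum (see also \cite{CS}). They describe the flexibility problem for geodesic flows in dimension at least three as wide open \cite[\S1.7.5]{BKR}. Their method starts from a system whose tangent bundle has a dominated splitting into lines, and no such starting point is available here.

The results that we know in higher dimension concern rigidity or generic behaviour. Butler \cite{Bu} showed that, under a pinching condition, equality of all the positive exponents forces constant curvature. Mitsutani \cite{Mit} showed that the spectrum is simple for generic $1/4$-pinched metrics. A proof of Katok's entropy rigidity conjecture was announced in \cite{OA}. Here we prove the counterpart of the realization theorem of \cite{BKR} for geodesic flows, in all dimensions.

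Throughout, $(M,g)$ is a closed connected $C^\infty$ Riemannian manifold of dimension $n=d+1$ and negative sectional curvature. Its geodesic flow $\phi^t$ on the unit tangent bundle $SM$ is Anosov, and the normalized Liouville measure $m$ is ergodic \cite{An}. The \emph{spectrum} $\lambda(g)=(\lambda_1,\dots,\lambda_d)$ is the list $\lambda_1\ge\dots\ge\lambda_d>0$ of positive Lyapunov exponents of $m$. We put $\Lambda_j=\lambda_1+\dots+\lambda_j$. The spectrum is \emph{simple} if it belongs to
$$\mathcal W_d=\{\xi\in\R^d:\ \xi_1>\dots>\xi_d>0\}.$$
It does not change under finite covers, and $\lambda(c^2g)=\lambda(g)/c$.

\subsection{Plane fields along unstable leaves}

The unstable leaf of $v\in SM$ is identified with a horosphere of the universal cover and carries the induced metric. Thus $E^u(v)$ is identified with $v^\perp$. We write $B(v,\rho)$ for the balls of this metric, and we call a closed ball a \emph{plaque}. We denote by $A^t(v)$ the restriction of $D\phi^t$ to $E^u(v)$, and also its exterior powers.

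\begin{definition}
A \emph{$j$-field} is a nowhere vanishing section $\sigma$ of $\wedge^jE^u$, defined on an open subset of an unstable leaf, whose values are decomposable. It spans a field of $j$-planes, on which $A^t$ has Jacobian
$$J^t(\sigma,v)=|A^t(v)\sigma(v)|/|\sigma(v)|.$$
\end{definition}

Suppose that the spectrum is simple. For an Oseledets regular $v$, the vectors of $\wedge^jE^u(v)$ with forward exponent less than $\Lambda_j$ form a hyperplane $H_j(v)$. For $j<d$ their exponents are at most $\Lambda_j-(\lambda_j-\lambda_{j+1})$, and $H_d(v)=0$. The quotient by $H_j$ is a line with exponent $\Lambda_j$, so for all $\sigma\in\wedge^jE^u(v)$
\begin{equation}\label{quotient}
|A^t(v)\sigma|\ge c_t(v)\dist(\sigma,H_j(v)),\qquad\text{where } \tfrac1t\log c_t(v)\to\Lambda_j .
\end{equation}

\begin{definition}[Transversality]
A metric is \emph{transversal} if its spectrum is simple and there is $r$ with the following property. On almost every unstable leaf, every $j$-field $\sigma$ of class $C^r$, $1\le j\le d$, satisfies $\sigma(v)\notin H_j(v)$ for Lebesgue almost every $v$ in its domain.
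\end{definition}

This is a form of irreducibility, and it will replace domination. Some replacement is necessary. For instance, when $n$ is odd $E^u$ has no nontrivial continuous subbundle, because it restricts on each fiber of $SM$ to the tangent bundle of an even-dimensional sphere.

\section{Statement of Results and Questions}

A hyperbolic manifold is \emph{arithmetic of simplest type} if it is commensurable with the quotient of $\mathbb H^n$ by the integral orthogonal group of a quadratic form (see \S\ref{covers}). Closed ones exist in every dimension.

\begin{theorem}\label{main}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type and dimension $n=d+1\ge2$. Every list $\xi_1>\dots>\xi_d>0$ is the spectrum of a real-analytic metric of negative sectional curvature on a finite cover of $M$. Moreover, one cover serves for all $\xi$ in any given compact subset of $\mathcal W_d$.
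\end{theorem}

\begin{corollary}
In each dimension the spectra of closed negatively curved manifolds are dense in $\{\xi_1\ge\dots\ge\xi_d\ge0\}$. For $n\ge3$, the ratio $\lambda_1/\lambda_d$ takes every value in $[1,\infty)$.
\end{corollary}

\begin{remark}
The volume is not normalized, so the content of the theorem lies in the ratios of the exponents. Lists with repetitions are not treated, and Butler's theorem shows that they are of a different nature.
\end{remark}

To hit a prescribed list exactly we need continuity. The results of Backes, Brown and Butler \cite{BBB} require holonomies, which are usually obtained from fiber bunching, and bunching fails when $\lambda_1/\lambda_d$ is large. Those of Buzzi, Crovisier and Sarig \cite{BCS} and of Burguet, Liao and Tong \cite{BLT} concern the sum of the positive exponents. We prove the following.

\begin{theorem}\label{continuity}
The transversal metrics form an open set in the $C^\infty$ topology, and the spectrum is continuous on this set.
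\end{theorem}

Theorem \ref{main} is proved by induction on the dimension. We cut a hyperbolic manifold along totally geodesic hypersurfaces and insert long, almost product collars, whose cross-sections have prescribed spectra. The next theorem computes the result. The congruence manifolds $M^n_q$ are defined in \S\ref{covers}, and $\kappa>0$ is the average of $\sqrt{1-x_n^2}$ over the unit sphere of $\R^n$.

\begin{theorem}\label{collar}
Let $n\ge3$, and let $h_1,\dots,h_{d-1}$ be negatively curved metrics on $M^{n-1}_{q_0}$ with spectra $\zeta^1,\dots,\zeta^{d-1}\in\mathcal W_{d-1}$. For $s\in(0,\infty)^{d-1}$ put $|s|=\sum s_i$ and
$$\bar\lambda(s)=\frac{(1,\dots,1)+\kappa\sum_i s_i(\zeta^i,0)}{1+|s|}\in\mathcal W_d .$$
Let $\mathcal D\subset(0,\infty)^{d-1}$ be a compact box and let $\varepsilon>0$. Then for some $q$ there is a continuous family $(g_s)_{s\in\mathcal D}$ of transversal metrics on $M^n_q$ with $|\lambda(g_s)-\bar\lambda(s)|\le\varepsilon$.
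\end{theorem}

Several ingredients are classical. The walls and the warping come from Millson \cite{Mil}, Gromov--Thurston \cite{GT} and Farrell--Jones \cite{FJ}. Using $r$ derivatives at the price of an error $O(1/r)$ is Yomdin's idea \cite{Yo}, applied to exponents in \cite{BCS,BLT}. That irreducibility should give continuity goes back to Furstenberg and Kifer \cite{FK}. We use Margulis' thickening argument as in \cite{KM1}, and we finish with a topological argument as in \cite{EK,BKR}.

\begin{question}
Does a single closed manifold of dimension $n\ge3$ carry every simple spectrum? Does every closed hyperbolic manifold?
\end{question}

\begin{question}
For $n\ge3$, which spectra occur on a given manifold when the volume is fixed?
\end{question}

\section{Preliminaries}

\subsection{Unstable leaves}

We identify the vectors of $T_vSM$ normal to the flow with the data $(Y,Y')$ of normal Jacobi fields. Then $E^u(v)$ is the graph of the second fundamental form $U(v)$ of the horosphere, which solves the Riccati equation along orbits. Let $u(v)$ be its least eigenvalue. If $-b^2\le K\le-a^2$, then $a\le U\le b$. For a decomposable $j$-vector $\sigma$, the derivative of $\log|A^t\sigma|$ is the trace of $U$ on the plane of $A^t\sigma$, so
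\begin{equation}\label{trace}
j\,u(\phi^tv)\le\frac{d}{dt}\log|A^t(v)\sigma|\le db .
\end{equation}
If the curvature is $-1$ along $\phi^{[-t,0]}v$, then $\tanh t\le U(v)\le\coth t$.

Local unstable leaves are smooth, and they vary continuously in every $C^k$ topology with $v$ and with $g$ \cite{HPS}. The unstable foliation is absolutely continuous \cite{An}. Hence almost every leaf is \emph{typical}: Lebesgue almost all of its points are Oseledets regular, and generic for the finitely many functions to which we apply Birkhoff's theorem.

Fix a sequence $\mathbf b=(b_k)_{k\ge0}$. For $0<a\le1/2$ let $\mathcal M(\mathbf b,a)$ be the class of closed Riemannian $n$-manifolds with $K\le-a^2$ and $|\nabla^k\Rm|\le b_k$ for all $k$. We fix $b\ge1$, depending only on $b_0$, such that $K\ge-b^2$. In our examples $a$ will tend to zero, so we need to know how the constants depend on it. The next lemma is proved in the Appendix.

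\begin{lemma}\label{poly}
For each $k$ there is $N_k=N_k(n,\mathbf b)$ such that, in $\mathcal M(\mathbf b,a)$, the $k$-th covariant derivatives along the leaves of $U$ and of the curvature tensor of the leaves are bounded by $a^{-N_k}$. The injectivity radius of the leaves is bounded below in terms of $b$.
\end{lemma}

For a plaque $P$, let $\nu$ be its normalized volume. The density of $\phi^t_*\nu$ on $\phi^tP$ is proportional to $\exp(-\int_0^t\tr U\circ\phi^{-t'}dt')$, as in \cite{PS}. The gradient of its logarithm is therefore at most $d\sup|\nabla U|/a$, whatever the size of $\phi^tP$.

\begin{lemma}[Bounded density]\label{cover}
There are $N_*=N_*(n,\mathbf b)$ and $C_0=C_0(n)$ with the following property in $\mathcal M(\mathbf b,a)$. Let $\rho\le a^{N_*}$, $t\ge0$, and let $E\subset\phi^tP$ be measurable. Suppose that for every $z\in E$ the ball $B(z,\rho)$ lies in $\phi^tP$, and that $E$ occupies at most a proportion $\eta$ of its volume. Then $\phi^t_*\nu(E)\le C_0\eta$.
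\end{lemma}

\begin{proof}
By Lemma \ref{poly}, for large $N_*$ the density varies by a factor at most $2$ on each of these balls, and the balls are $2$-bi-Lipschitz to Euclidean ones. Take a maximal $\rho$-separated subset of $E$. The balls of radius $\rho$ around its points cover $E$, and those of radius $\rho/2$ are disjoint. Now add up their measures.
\end{proof}

The \emph{frequency} of an event $\mathcal E\subset P\times[0,\infty)$ is
$$\fr(\mathcal E)=\limsup_{\mathcal T\to\infty}\frac1{\mathcal T}\int_0^{\mathcal T}\nu\{x:(x,t)\in\mathcal E\}\,dt .$$
On a typical leaf, the event $\phi^tx\in E$ has frequency $m(E)$. For a $j$-field $\sigma$ defined near $P$ we put
$$\chi(P,\sigma)=\liminf_{t\to\infty}\frac1t\int_P\log J^t(\sigma,x)\,d\nu(x).$$

\begin{lemma}\label{criterion}
Let $\bar\lambda\in\mathcal W_d$ have partial sums $\bar\Lambda_j$ and consecutive differences larger than $6\varepsilon$. Suppose that there is $r$ such that, for all $j$,
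$$\Lambda_j(g)\le\bar\Lambda_j+\varepsilon\qquad\text{and}\qquad\chi(P,\sigma)\ge\bar\Lambda_j-\varepsilon$$
for all plaques $P$ in typical leaves and all $C^r$ $j$-fields $\sigma$ defined near $P$. Then $|\Lambda_j(g)-\bar\Lambda_j|\le\varepsilon$ for all $j$, and $g$ is transversal.
\end{lemma}

\begin{proof}
On a typical leaf the limit $\chi(x)=\lim\frac1t\log J^t(\sigma,x)$ exists almost everywhere and is at most $\Lambda_j$. By \eqref{trace} and dominated convergence, its average on $P$ is $\chi(P,\sigma)$. Lebesgue's differentiation theorem gives $\chi(x)\ge\bar\Lambda_j-\varepsilon$ almost everywhere. This proves the first claim, and it gives $\chi(x)\ge\Lambda_j-2\varepsilon$. For $j<d$ we have $\lambda_j-\lambda_{j+1}=2\Lambda_j-\Lambda_{j-1}-\Lambda_{j+1}>2\varepsilon$. Hence the spectrum is simple and $\sigma(x)\notin H_j(x)$ almost everywhere.
\end{proof}

\subsection{Congruence covers}\label{covers}

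Let $\mathfrak o$ be the ring of integers of a totally real number field, and let
$$F_n=-c_0x_0^2+c_1x_1^2+\dots+c_nx_n^2,\qquad 0<c_i\in\mathfrak o,$$
be anisotropic over this field, with all its other Galois conjugates definite. The group $\Gamma^n$ of $\mathfrak o$-integral isometries of $F_n$ that preserve the upper sheet is a cocompact lattice of isometries of $\mathbb H^n$. By definition, and after diagonalization, the manifolds of Theorem \ref{main} are those commensurable with some $\Gamma^n\backslash\mathbb H^n$.

For an integer $q\ge3$, the subgroup $\Gamma^n_q$ of matrices congruent to the identity modulo $q$ is normal, torsion free and contained in $G=SO^0(n,1)$. We put $M^n_q=\Gamma^n_q\backslash\mathbb H^n$. The forms $F_2,\dots,F_{n-1}$ obtained by dropping the last variables have the same properties and define $M^2_q,\dots,M^{n-1}_q$.

\begin{lemma}\label{walls}
Let $n\ge3$, let $q\to\infty$ through the powers of $q_0\ge3$, and put $T=T_q=\vol M^n_q/\vol M^{n-1}_q$. Then $T\to\infty$ and $\vol M^n_q\le T^C$. For large $q$, the manifold $M^n_q$ contains $d-1$ disjoint, embedded, two-sided, totally geodesic copies of $M^{n-1}_q$, called \emph{walls}. Any two distinct lifts of walls to $\mathbb H^n$ are at distance at least $w_q$, where $w_q\to\infty$.
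\end{lemma}

\begin{proof}
If $\gamma\in\Gamma^n_q\setminus\{I\}$, some entry of $\gamma-I$ is a nonzero element of $q\mathfrak o$, so one of its conjugates has modulus at least $q$. The nontrivial conjugates of $\Gamma^n$ are bounded. Hence, for large $q$, $\|\gamma\|\ge q-1$, and $\gamma$ moves the base point by at least $\log q-C$. By normality and cocompactness it moves every point by at least $\log q-C$, with a larger $C$.

The reflection $\iota$ in $W=\{x_n=0\}$ belongs to $\Gamma^n$. An element of $\Gamma^n_q$ that preserves $W$ fixes the last basis vector, since $q\ge3$. So the stabilizer of $W$ is $\Gamma^{n-1}_q$, and it preserves the sides. If $\gamma W\ne W$, then $\iota\gamma\iota\gamma^{-1}$ is a nontrivial element of $\Gamma^n_q$, with infimal displacement $2\dist(W,\gamma W)$. Therefore $M^{n-1}_q$ embeds in $M^n_q$ with a collar of half-width $(\log q-C)/4$. This gives $T\ge cq^{d/4}$, whereas $\vol M^n_q\le Cq^C$.

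Finally, choose powers $q'$ of $q_0$ that tend to infinity so slowly that $T_q/T_{q'}\ge d$. The preimage of $M^{n-1}_{q'}$ in $M^n_q$ consists of $T_q/T_{q'}$ deck translates of $M^{n-1}_q$. Take $d-1$ of them, and $w_q=(\log q'-C)/2$.
\end{proof}

Let $X_q=\Gamma^n_q\backslash G$ be the oriented frame bundle of $M^n_q$, with Haar probability $\mu$ and frame flow $x\mapsto x\alpha_t$. Let $\|\cdot\|_l$ be the Sobolev norm of order $l$ in $L^2(\mu)$.

\begin{theorem}[\cite{BS,Cl,KM2}]\label{mixing}
There are $C,\gamma>0$ and $l$, independent of $q$, such that for smooth functions $\psi_1,\psi_2$ on $X_q$
$$\Big|\int\psi_1(x)\psi_2(x\alpha_t)\,d\mu-\int\psi_1\,d\mu\int\psi_2\,d\mu\Big|\le Ce^{-\gamma|t|}\|\psi_1\|_l\|\psi_2\|_l .$$
\end{theorem}

Indeed, the first eigenvalue of the Laplacian of $M^n_q$ is bounded away from zero \cite{BS,Cl}. So the representations $L^2_0(X_q)$ are uniformly isolated from the trivial one, and the estimate on matrix coefficients in \cite[\S3]{KM2} applies.

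\section{Technical Regularity Results and proof of Theorem \ref{continuity}}

Let $\sigma$ be a $C^r$ $j$-field defined near a plaque $P$, and let $\sigma_t=A^t\sigma\circ\phi^{-t}$ be its image on $\phi^tP$. A point $z\in\phi^tP$ is \emph{$\rho$-regular} if $B(z,\rho)\subset\phi^tP$ and
\begin{equation}\label{regular}
\rho^k|\nabla^k\sigma_t|\le|\sigma_t|\quad\text{on }B(z,\rho),\qquad1\le k\le r .
\end{equation}
The following proposition is used in the proofs of both Theorem \ref{continuity} and Theorem \ref{collar}.

\begin{proposition}\label{reg}
Given $n$, $\mathbf b$ and $\eta,u_0>0$, there is $r_0$ such that for each $r\ge r_0$ there is $N$ with the following property. For every $a$, every manifold in $\mathcal M(\mathbf b,a)$, every $P$ and $\sigma$ as above, and every $\rho\le a^N$,
$$\fr\{(x,t):\ u(\phi^tx)\ge u_0\text{ and }\phi^tx\text{ is not $\rho$-regular}\}\le\eta .$$
\end{proposition}

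\subsection{Proof of Proposition \ref{reg}}

Pull everything back to $P$. Then $\sigma$ is a fixed tensor, and the metric $g_t$ of the leaf evolves by $\partial_tg_t=2g_t(U\cdot,\cdot)$. The derivative of its Levi-Civita connection is linear in $\nabla U$. So $\partial_t\nabla^k\sigma$ is a universal sum of contractions of $\nabla^iU\otimes\nabla^{k-i}\sigma$, with $1\le i\le k$.

Let $\Theta\ge1$ be a power of $1/a$ that bounds the tensors of Lemma \ref{poly} up to order $r$. The tensor $\nabla^k\sigma$ has $j$ upper and $k$ lower indices. Hence, for $0\le k\le r$,
\begin{equation}\label{evolution}
\partial_t|\nabla^k\sigma|\le(db-ku)\,|\nabla^k\sigma|+C_r\Theta\sum_{i<k}|\nabla^i\sigma| .
\end{equation}
Choose a power $\omega$ of $a$, smaller than $a^{N_*}$ and than the injectivity radius of the leaves, such that $3rC_r\Theta\omega\le1$ and $\Theta\omega\le\min(1,u_0/2)$. Its exponent depends only on $n,\mathbf b,r,u_0$.

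For $x$ interior to $P$ and all large $t$, the unit ball around $z=\phi^tx$ lies in $\phi^tP$. The other pairs $(x,t)$ have frequency zero and we ignore them. Define
$$n_k(z)=\omega^k|\nabla^k\sigma_t(z)|\quad(k<r),\qquad n_r(z)=\omega^r\max_{\bar B(z,\omega)}|\nabla^r\sigma_t|,$$
and $\mathcal N(z)=\max_{k\le r}n_k(z)$. Taylor's formula along geodesics from $z$ gives
\begin{equation}\label{taylor}
\omega^k|\nabla^k\sigma_t|\le3\,\mathcal N(z)\quad\text{on }\bar B(z,\omega),\qquad0\le k\le r .
\end{equation}
Call $z$ \emph{tame} if $\mathcal N(z)=n_k(z)$ for some $k<r$.

\emph{Most points are tame.} The function $t\mapsto\mathcal N(\phi^tx)$ is continuous, and the sets $\phi^{-t}\bar B(\phi^tx,\omega)$ decrease with $t$. By \eqref{evolution} and \eqref{taylor}, the upper right derivative of $\log\mathcal N(\phi^tx)$ is always at most $db+1$. If $\phi^tx$ is not tame and $u(\phi^tx)\ge u_0$, then $u\ge u_0/2$ on the whole ball, and this derivative is at most $db+1-ru_0/2$. On the other hand $\mathcal N(\phi^tx)\ge|\sigma(x)|$, by \eqref{trace}. Integrating, we see that the times of the second kind have upper density at most $2(db+1)/(ru_0)$, for each $x$. We choose $r_0$ so that this is at most $\eta/2$.

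\emph{Most tame points are regular.} We claim that there is $\eta'\in(0,1)$, depending only on $n,r,\eta$, such that for every tame $z$ the set $\{|\sigma_t|\le3\eta'\mathcal N(z)\}$ occupies at most a proportion $\eta/(2C_0)$ of $B(z,\omega/6)$.

To see this, rescale the leaf by $1/\omega$ and normalize $\mathcal N(z)=1$. The curvature and its first $r$ derivatives are now at most $1$, so in normal coordinates the metric is bounded in $C^r$ \cite{Ei}. By \eqref{taylor}, $\sigma_t$ is bounded in $C^r$ on the unit ball. By tameness and \eqref{taylor}, there is $k<r$ with $|\nabla^k\sigma_t|\ge1/2$ on the closed ball of radius $1/6$. If the claim failed, a limit would give a $C^{r-1}$ map which vanishes on a set of positive measure, and whose $(r-1)$-jet is nowhere zero on that set. This is impossible, because the derivative of a $C^1$ map vanishes almost everywhere on its zero set, and we can apply this fact $r-1$ times.

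Let $E_t$ be the set of tame points $z\in\phi^tP$ with $|\sigma_t(z)|\le\eta'\mathcal N(z)$. If $z\in E_t$ and $y\in E_t\cap B(z,\omega/6)$, then $\mathcal N(y)\le3\mathcal N(z)$ by \eqref{taylor}, because $y$ is tame. So $|\sigma_t(y)|\le3\eta'\mathcal N(z)$. The claim and Lemma \ref{cover} give $\phi^t_*\nu(E_t)\le\eta/2$.

Finally, let $z\notin E_t$ be tame and $\rho\le\eta'\omega/6$. By \eqref{taylor}, on $B(z,\rho)$ we have $|\sigma_t|\ge\eta'\mathcal N(z)/2$ and $\rho^k|\nabla^k\sigma_t|\le\eta'\mathcal N(z)/2$ for $1\le k\le r$. So $z$ is $\rho$-regular. Since $a\le1/2$, we have $a^N\le\eta'\omega/6$ for a suitable $N$ that does not depend on $a$. \qed

\subsection{Proof of Theorem \ref{continuity}}

Let $g$ be transversal, with regularity $r_1$ in the definition. For each small $\varepsilon>0$ we show that all $g'$ close enough to $g$ satisfy the hypotheses of Lemma \ref{criterion} with $\bar\lambda=\lambda(g)$. This proves both assertions. We identify the unit tangent bundles of nearby metrics by rescaling vectors.

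The function $\Lambda_j(g')=\inf_t\frac1t\int\log\|\wedge^jA^t\|\,dm'$ is upper semicontinuous, which gives the first hypothesis.

For the second, fix $j$ and a small $\eta>0$. Since $g'$ will tend to $g$ in the $C^\infty$ topology, we may argue along a sequence, and so assume that all the metrics lie in one class $\mathcal M(\mathbf b,a)$. Apply Proposition \ref{reg} with $u_0=a$ and some $r>r_1$, and fix a corresponding $\rho\le a^{N_*}$.

Let $\mathcal V(v,g')$ be the set of $j$-fields on $B(v,\rho)$ of class $C^{r-1,1}$ that have norm $1$ at $v$ and satisfy \eqref{regular} almost everywhere. Their norms lie between $e^{-1}$ and $e$. By the Arzel\`a--Ascoli theorem and the continuous dependence of the leaves, these sets are compact for local uniform convergence and vary upper semicontinuously with $(v,g')$.

Say that $\sigma$ is \emph{$\tau$-slow} at $y$ if $\log J^\tau(\sigma,y)\le\tau(\Lambda_j(g)-\eta)$. Let $p_\tau(v,g')$ be the supremum, over $\sigma\in\mathcal V(v,g')$, of the proportion of $B(v,\rho/2)$ on which $\sigma$ is $\tau$-slow. For fixed $\tau$, the function $p_\tau$ is upper semicontinuous.

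For almost every $v$ we have $p_\tau(v,g)\to0$ as $\tau\to\infty$. Indeed, let $\tau_i\to\infty$, and let $\sigma_i\in\mathcal V(v,g)$ converge to $\sigma$. The limit is of class $C^{r_1}$, so $\sigma(y)\notin H_j(y)$ for almost every $y$. By \eqref{quotient}, at such a point $\sigma_i$ is not $\tau_i$-slow when $i$ is large. Dominated convergence and compactness give the assertion.

Hence there are $\tau$ and an open set $\Omega\subset SM$ such that, for $g'$ close to $g$, we have $m'(\Omega)>1-\eta$ and $p_\tau(\cdot,g')<\eta$ on $\Omega$. Let $P$ be a plaque in a typical leaf of $g'$, and let $\sigma$ be a $C^r$ $j$-field near $P$. The event that $\phi^tx$ is not $\rho$-regular, or is not in $\Omega$, has frequency at most $2\eta$. By Lemma \ref{cover} with radius $\rho/2$, the $\rho$-regular points of $\Omega$ at which $\sigma_t$ is $\tau$-slow have $\phi^t_*\nu$-measure at most $C_0\eta$. Moreover,
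$$\log J^{\mathcal T}(\sigma,x)=\int_0^{\mathcal T}\frac1\tau\log J^\tau(\sigma_t,\phi^tx)\,dt+O(\tau),$$
and the integrand is nonnegative. Therefore
$$\chi(P,\sigma)\ge\big(1-(2+C_0)\eta\big)\big(\Lambda_j(g)-\eta\big),$$
which is at least $\Lambda_j(g)-\varepsilon$ if $\eta$ is small. \qed

\section{Long Collars and Lyapunov Exponents}

In this section we prove Theorem \ref{collar}. Let $\Sigma=M^{n-1}_{q_0}$, with hyperbolic metric $h_0$. We let $q\to\infty$ as in Lemma \ref{walls}, so each wall covers $\Sigma$. All estimates are uniform in $s\in\mathcal D$, and $o(1)$ refers to $q\to\infty$. We put $\Lambda_d(h_i)=\Lambda_{d-1}(h_i)$, so that the partial sums of $\bar\lambda(s)$ are
$$\bar\Lambda_j(s)=\frac{j+\kappa\sum_is_i\Lambda_j(h_i)}{1+|s|},\qquad1\le j\le d .$$

\subsection{The metrics}

Choose a smooth function $f$ on $\R$ that is constant for $y\le0$, has $f''>0$ for $y>0$, and equals $\cosh y$ for $y\ge1$. Then $f(0)\ge\cosh1-\sinh1>0$. Let $h$ be one of the $h_i$, and let $R\ge8$. Let $\hat h_y$ be the convex combination of $f(0)^{-2}h$ and $h_0$ given by a fixed cutoff function of $y/R$, equal to the first metric for $y\le R/2$ and to the second for $y\ge3R/4$. On $\Sigma\times\R$ consider
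$$g^\infty=dy^2+f(y)^2\hat h_y .$$
It is the product $dy^2+h$ for $y\le0$, and it is hyperbolic for $y\ge R-2$.

Near a level $y_0\ge R/2$, rescale the coordinates of $\Sigma$ by $\cosh y_0$. As $R\to\infty$, the metric converges in $C^2$, uniformly in $y_0$, to the hyperbolic metric $dy^2+e^{2(y-y_0)}|dx|^2$. We fix $R$ so large that, for every $h_i$, the curvature is at most $-1/2$ and $\partial_y(f^2\hat h_y)>0$ for $y\ge R/2$. For $y\le R/2$ the metric is a warped product, and its sectional curvatures are convex combinations of $-f''/f$ and of the numbers $(K_{\hat h}-f'^2)/f^2$. So $g^\infty$ has nonpositive curvature, and $y$ is a convex function.

For large $\ell$ and $y\ge-\ell$, replace $f$ by
$$f_\ell(y)=f(y)+\ell^{-4}\vartheta(y)(y+\ell)^2,$$
where $\vartheta$ is a cutoff function equal to $1$ for $y\le1$ and to $0$ for $y\ge2$. Extend the metric by reflection in $y=-\ell$, and call it $g^\ell$. It is smooth. The difference $f_\ell-f$ is $O(\ell^{-2})$ with all its derivatives, and $f_\ell''\ge2\ell^{-4}$. So $g^\ell$ has curvature at most $-c\ell^{-4}$, its curvature tensor has derivatives bounded independently of $\ell$, and $y$ is convex for $y\ge-\ell$. We call $\{-2\ell\le y\le0\}$ the \emph{product part}.

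Now remove from $M^n_q$ the open $R$-neighbourhoods of the walls, and call the remainder $M^\circ$. In place of the $i$-th neighbourhood glue the corresponding cover of $(\Sigma\times[-2\ell_i-R,R],g^{\ell_i})$, built from $h_i$, where
$$\ell_i=\frac{s_iT\vol(\Sigma,h_0)}{2\vol(\Sigma,h_i)} .$$
After reparametrizing the intervals, this is a continuous family of metrics $g_s$ on $M^n_q$. For large $q$ they lie in $\mathcal M(\mathbf b,a)$, with $a=T^{-3}$ and $\mathbf b$ independent of $q$. The volumes of $M^\circ$, of the $i$-th product part and of the rest are the hyperbolic volume of $M^n_q$ multiplied by $1-o(1)$, $s_i+o(1)$ and $o(1)$, respectively.

\begin{lemma}\label{upper}
For all $j$ we have $\Lambda_j(g_s)\le\bar\Lambda_j(s)+o(1)$.
\end{lemma}

\begin{proof}
By subadditivity, $\Lambda_j(g_s)\le\frac1t\int\log\|\wedge^jD\phi^t\|\,dm$ for each $t$, where $D\phi^t$ acts on all normal Jacobi data. Fix $t$ and let $q\to\infty$. The right side converges to the average of the same quantity for $\mathbb H^n$ and for the products $(\Sigma,h_i)\times\R$, with weights $1/(1+|s|)$ and $s_i/(1+|s|)$. In a product, a typical geodesic that makes angle $\theta$ with $\Sigma$ has normal exponents $\pm\zeta^i_k\cos\theta$, $0$, $0$. The average of $\cos\theta$ is $\kappa$. Now let $t\to\infty$.
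\end{proof}

The reverse inequality is the main point. It requires showing that the growth acquired in one passage through a collar is rarely cancelled in the next.

\begin{proposition}\label{lower}
For every $\varepsilon>0$ there is $r$ such that, for all large $q$, all $s\in\mathcal D$, all plaques $P$ in typical leaves of $g_s$ and all $C^r$ $j$-fields $\sigma$ near $P$,
$$\chi(P,\sigma)\ge\bar\Lambda_j(s)-\varepsilon .$$
\end{proposition}

Theorem \ref{collar} follows from Lemma \ref{upper}, Proposition \ref{lower} and Lemma \ref{criterion}, because the consecutive differences of $\bar\lambda(s)$ are bounded below on $\mathcal D$.

The rest of the section proves the proposition, for a fixed $j$ and with $O(\varepsilon)$ in place of $\varepsilon$. After $\varepsilon$ we choose small numbers $\beta,\delta,\eta$, in this order, and finally $q$. We put $S=\delta T$.

\subsection{Crossing a collar}

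We work over $\Sigma$, at one end of a collar, with $h=h_i$ and $\ell=\ell_i$. A unit vector at $y=0$ that points into the product part is described by its angle $\theta$ with $\Sigma$ and by the direction $w\in S(\Sigma,h)$ of its projection. By the theorems of Lusin and Egorov there is a compact set $\Omega\subset S(\Sigma,h)$ of measure at least $1-\varepsilon$ with the following property. For the geodesic flow of $h$ and all indices up to $d-1$, the hyperplanes in \eqref{quotient} are continuous on $\Omega$, and the convergence there is uniform. Let $\mathcal K$ be the set of vectors with $w\in\Omega$ and $\varepsilon\le\theta\le\pi/2-\varepsilon$.

In a warped product, geodesics project to reparametrized geodesics of $h$, and $f_\ell\cos\theta$ is constant along them. So the orbit of $v\in\mathcal K$ crosses the product part, and its projection has length
$$L=2\ell\cot\theta\,(1+o(1)).$$
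Let $\pi$ be the derivative of the map $v\mapsto w$, followed by the projection onto the unstable space $E^u_h(w)$ along the weak stable space. It is bounded along these crossings, and it conjugates the derivative of a crossing to the cocycle $A^L_h(w)$ of $h$.

For $g^\infty$, the map $\pi$ sends the graph of any symmetric operator $\hat U\ge0$ on $v^\perp$ \emph{onto} $E^u_h(w)$. Indeed, if $Y$ is tangent to $\Sigma$ and normal to $w$, then the Jacobi data $(Y,\hat UY)$ project to $(Y,\hat U_1Y/\cos\theta)$, where $\hat U_1\ge0$ is the compression of $\hat U$. These data form a complement of $E^s_h(w)$, which is the graph of a negative definite operator. By compactness, the surjectivity is uniform for $v\in\mathcal K$ and $0\le\hat U\le b$, and it persists for $g^\ell$ when $\ell$ is large.

Put $\tau=(R+2)/\sin\varepsilon$. By convexity of $y$, the flow box
$$\mathcal Y=\{\phi^{-t}v:\ v\in\mathcal K,\ \tau\le t\le\tau+1\}$$
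lies in the hyperbolic region $R+2\le y\le\tau+1$. This holds for $g^\ell$ and for $g^\infty$, and the flow boxes of $g^\ell$ converge to that of $g^\infty$.

For $g^\infty$ and $z=\phi^{-t}v\in\mathcal Y$, define $\Pi_z:z^\perp\to E^u_h(w)$ by $\Pi_z(Y)=\pi D\phi^t(Y,Y)$. In nonpositive curvature a solution of the Riccati equation that starts at $I$ stays positive, so $\Pi_z$ is onto. For $j<d$ let
$$\mathcal B=\{(z,V):\ z\in\mathcal Y,\ V\subset z^\perp\text{ a $j$-plane},\ \wedge^j\Pi_z(\wedge^jV)\subset H_j(w)\}.$$
This is a compact subset of the Grassmann bundle. Decomposable vectors span $\wedge^jz^\perp$, so each fiber of $\mathcal B$ is a proper algebraic subset of the Grassmannian. Thus $\mathcal B$ has measure zero, and the volume $\upsilon(\beta)$ of its $3\beta$-neighbourhood $\mathcal B^{3\beta}$ tends to $0$ with $\beta$. For $j=d$ we put $\mathcal B=\emptyset$.

From now on $\mathcal K$, $\mathcal Y$ and $\mathcal B^\beta$ also denote the unions of the lifts of these sets to the $2(d-1)$ ends of collars in $(M^n_q,g_s)$. Call $z\in\mathcal Y$ \emph{short} if the geodesic $\phi^{[-3S,0]}z$ is not contained in $M^\circ$.

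\begin{lemma}\label{cross}
There is $c>0$ such that the following holds for large $q$. If $z\in\mathcal Y$ is not short and $(z,V)\notin\mathcal B^\beta$, then during the next crossing of the product part the image of $V$ is expanded with Jacobian at least $c\,e^{L(\Lambda_j(h)-\varepsilon)}$.
\end{lemma}

\begin{proof}
Let $j<d$ and $z=\phi^{-t}v$. Since $z$ is not short, $U(z)=I+o(1)$. So, as $q\to\infty$, the maps $\pi A^t(z)$ converge uniformly to the maps $\Pi$. By compactness and the continuity of $H_j$ on $\Omega$, the image under $\pi A^t(z)$ of a unit $j$-vector of $V$ stays at distance at least some $\beta'>0$ from $H_j(w)$. Now use \eqref{quotient} for $h$, the conjugacy $\pi$, and the boundedness of $\pi$ and $A^t(z)$.

Let $j=d$. All singular values of the cocycle are at least $1$, so its determinant is at least its Jacobian on any $(d-1)$-plane. Choose a $(d-1)$-plane of $E^u(v)$ on which $\pi$ is uniformly invertible, and argue in the same way, using $H_{d-1}(w)=0$.
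\end{proof}

\subsection{Exceptional crossings are rare}

In this subsection $C$ may depend on $\varepsilon$, but not on $\beta,\delta,\eta$ or $q$.

\begin{lemma}\label{short}
The set of short vectors has $m$-measure at most $C(\delta+o(1))/T$.
\end{lemma}

\begin{proof}
Let $0\le\psi_0\le1$ be a fixed smooth function of the hyperbolic distance to the walls, equal to $1$ up to distance $\tau+2$ and to $0$ beyond $\tau+3$. Then $\int\psi_0\,d\mu+\|\psi_0\|_l^2\le C/T$.

The backward orbit of a short vector is a hyperbolic geodesic until it first leaves $M^\circ$, at a time $t_1\le3S$. In $\mathbb H^n$ it moves away from the lift of the wall near which it starts. So at time $t_1$ it is near another lift, and $t_1\ge w_q-C$. The function $\psi_0$ equals $1$ at its starting point, and also on its hyperbolic continuation during $[t_1,t_1+1]$. Over $M^\circ$ the measure $m$ is at most the hyperbolic Liouville measure. By Theorem \ref{mixing}, the measure of the short vectors is therefore at most
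$$\int_{w_q-C}^{3S+1}\!\!\int\psi_0(x)\psi_0(x\alpha_{-t})\,d\mu\,dt\le\frac{C(3S+1)}{T^2}+\frac{Ce^{-\gamma w_q}}{T}.\qedhere$$
\end{proof}

Let $r=r_0$ and $N$ be given by Proposition \ref{reg} for $\eta$ and $u_0=1/2$. They do not depend on $q$. Put $\rho=a^N=T^{-3N}$, after increasing $N$ so that $N\ge N_*$ and $|\nabla U|\le1/\rho$. Let $P$ and $\sigma$ be as in Proposition \ref{lower}, and let $V_t$ be the plane field of $\sigma_t$.

For $t'\ge S$, let $E(t,t')$ be the set of $\rho$-regular points $z\in\phi^tP$ such that the geodesic $\phi^{[0,t']}z$ lies in $M^\circ$ and $(\phi^{t'}z,A^{t'}V_t(z))\in\mathcal B^\beta$.

\begin{lemma}\label{thick}
Uniformly in $P$, $\sigma$, $t\ge0$ and $t'\ge S$,
$$\phi^t_*\nu\big(E(t,t')\big)\le C(\upsilon(\beta)+o(1))/T .$$
\end{lemma}

\begin{proof}
Write $E=E(t,t')$ and $\varrho=\rho^2$. By Lemma \ref{cover} it suffices to bound the proportion of $E$ in $D=B(z,\varrho)$, for $z\in E$. The metric is hyperbolic near $D$, and $U$ and $V_t$ vary by $O(\rho)$ on $D$.

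Choose a frame over $z$ whose first $j$ normal vectors span $(I+U(z))V_t(z)$. Extend it to a section $y\mapsto\hat y\in X_q$ over $D$, by restricting a translate of a fixed smooth local section of the frame bundle. Let $Q\subset G$ be the parabolic subgroup whose orbits consist of the frames with a given forward endpoint, and let $Q_\varrho$ be its ball of radius $\varrho$ around the identity.

The tangent spaces of $D$ are graphs of operators $0\le U\le b$, and they vary by $O(\rho)$. The hyperbolic stable space is the graph of $-I$. So $D$ is almost flat and uniformly transverse to the weak stable foliation of the hyperbolic metric. Hence $(y,p)\mapsto\hat yp$ embeds $D\times Q_\varrho$ in a ball of radius $C\varrho$ in $X_q$, with Jacobian bounded below.

If $y\in E\cap D$, its orbit is hyperbolic up to time $t'$, and in a parallel frame
$$A^{t'}(y)=\cosh t'\,I+\sinh t'\,U(y)=\tfrac12e^{t'}\big(I+U(y)+O(e^{-2t'})\big).$$
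Conjugation by $\alpha_{t'}$ does not expand $Q$. So for every $p\in Q_\varrho$, the frame $\hat yp\alpha_{t'}$ determines a vector and a $j$-plane at distance $O(\rho+e^{-2S})$ from $(\phi^{t'}y,A^{t'}V_t(y))$. For large $q$ they belong to $\mathcal B^{2\beta}$.

Fix a smooth function with values in $[0,1]$ that equals $1$ on $\mathcal B^{2\beta}$ and is supported in $\mathcal B^{3\beta}$, and let $\psi$ be its lift to $X_q$. Then $\int\psi\,d\mu\le C\upsilon(\beta)/T$, and $\|\psi\|_l$ is bounded independently of $q$. Let $\psi_1\ge0$ be a bump function equal to $1$ on the above ball of radius $C\varrho$, with $\int\psi_1\,d\vol\le C\varrho^{\dim G}$ and $\|\psi_1\|_l\le C\varrho^{-l}$. We have shown that
$$\vol(E\cap D)\,\varrho^{\dim Q}\le C\int_{X_q}\psi_1(x)\psi(x\alpha_{t'})\,d\vol(x).$$
Since $\dim G=d+\dim Q$, Theorem \ref{mixing} gives
$$\frac{\vol(E\cap D)}{\vol D}\le C\int\psi\,d\mu+C\|\psi\|_l\,\varrho^{-l-\dim G}\,e^{-\gamma\delta T}\vol X_q .$$
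Both $1/\varrho$ and $\vol X_q$ are bounded by fixed powers of $T$, so the last term is $o(1/T)$.
\end{proof}

Call $(x,t)$ \emph{bad} if $t\ge3S$, the vector $\phi^tx$ lies in $\mathcal Y$ and is not short, and $(\phi^tx,V_t(\phi^tx))\in\mathcal B^\beta$.

\begin{lemma}\label{bad}
The bad pairs have frequency at most $C(\eta/\delta+\upsilon(\beta)+o(1))/T$.
\end{lemma}

\begin{proof}
Let $(x,t)$ be bad and $t'\in[S,2S]$. The point $z=\phi^{t-t'}x$ has spent the previous $S$ units of time in $M^\circ$, so $u(z)\ge1/2$. Either $z$ is not $\rho$-regular, or $z\in E(t-t',t')$. We average this alternative over $t'\in[S,2S]$.

Fix $x$ and $t_0$. If $(x,t_0+t')$ is bad with $t'\in[S,2S]$, then $t_0+t'$ precedes by at most $\tau+1$ the first exit from $M^\circ$ after time $t_0$. So these $t'$ form a set of measure at most $\tau+1$. By Fubini's theorem and Proposition \ref{reg}, the first alternative contributes at most $(\tau+1)\eta/S$ to the frequency. The second is bounded by Lemma \ref{thick}.
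\end{proof}

\subsection{Proof of Proposition \ref{lower}}

By \eqref{trace}, $\log J^t(\sigma,x)$ is nondecreasing in $t$. We add its increments in $M^\circ$ and in the product parts.

Fix $t_0$ with $\tanh t_0\ge1-\varepsilon$. The vectors that have spent the previous $t_0$ units of time in $M^\circ$ have measure $1/(1+|s|)-o(1)$, and they satisfy $u\ge1-\varepsilon$. They contribute at least $j(1-\varepsilon)/(1+|s|)-o(1)$ to $\chi(P,\sigma)$.

The flux of the Liouville measure through $y=0$ is proportional to $\sin\theta$ times the natural measure on the unit vectors based there. Since $L\sin\theta=2\ell\cos\theta\,(1+o(1))$, Birkhoff's theorem shows that the crossings of the $i$-th product part that start in $\mathcal K$, at either end, have total projected length
$$\frac{\kappa s_i}{1+|s|}\,(1-O(\varepsilon))+o(1)$$
per unit of time. Their number per unit of time is $O(1/T)$, and each has $L\le CT$.

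Each of these crossings is preceded by a time interval of length $1$ spent in $\mathcal Y$. Lemma \ref{cross} applies to the crossing unless all the times in this interval are short or bad. By Lemmas \ref{short} and \ref{bad}, the crossings to which it does not apply have total projected length at most
$$C\big(\delta+\eta/\delta+\upsilon(\beta)+o(1)\big)$$
per unit of time, on average over $P$. We choose $\beta$, $\delta$ and then $\eta$ so that this is at most $\varepsilon+o(1)$. The constant $c$ of Lemma \ref{cross} costs $O(1/T)$ per unit of time. Altogether,
$$\chi(P,\sigma)\ge\frac{j+\kappa\sum_is_i\Lambda_j(h_i)}{1+|s|}-O(\varepsilon)-o(1),$$
where the constant in $O(\varepsilon)$ depends only on $\mathcal D$ and the $h_i$. \qed

\section{Realization of Spectra}

\subsection{Proof of Theorem \ref{main}}

We prove by induction on $n$ that for every compact set $\mathcal X\subset\mathcal W_d$ there is $q$ such that each $\xi\in\mathcal X$ is the spectrum of an analytic negatively curved metric on $M^n_q$. The theorem follows by lifting these metrics to a common finite cover of $M$ and $M^n_q$.

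For $n=2$ it suffices to rescale the hyperbolic metric. Let $n\ge3$, and define
$$\Psi:\mathcal W_d\to\mathcal W_{d-1},\qquad\Psi(\xi)=\Big(\frac{\xi_1}{\xi_d}-1,\dots,\frac{\xi_{d-1}}{\xi_d}-1\Big).$$
Two lists have the same image if and only if they are proportional.

The set $\mathcal W_{d-1}$ is an open simplicial cone. Choose linearly independent $\zeta^1,\dots,\zeta^{d-1}\in\mathcal W_{d-1}$ so close to its extreme rays that $\Psi(\mathcal X)$ lies in the open cone that they span. By the inductive hypothesis they are the spectra of metrics $h_i$ on one manifold $M^{n-1}_{q_0}$. In the notation of Theorem \ref{collar},
$$\Phi(s):=\Psi(\bar\lambda(s))=\kappa\sum_is_i\zeta^i$$
is the restriction of a linear isomorphism. Let $\mathcal D\subset(0,\infty)^{d-1}$ be a compact box that contains the $\varepsilon_0$-neighbourhood of $\Phi^{-1}\Psi(\mathcal X)$, for some $\varepsilon_0>0$. Theorem \ref{collar} gives $q$ and a continuous family of transversal metrics $g_s$ on $M^n_q$ such that
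\begin{equation}\label{close}
|\Phi^{-1}\Psi(\lambda(g_s))-s|<\varepsilon_0\qquad\text{for all }s\in\mathcal D .
\end{equation}

By Theorem \ref{continuity}, the map $s\mapsto\lambda(g_s)$ is continuous. By the same theorem, this continuity and \eqref{close} persist for all continuous families that are uniformly close to $(g_s)$ in the $C^\infty$ topology. Approximating finitely many $g_s$ by analytic metrics and using a partition of unity on $\mathcal D$, we may therefore assume that every $g_s$ is analytic.

Let $\xi\in\mathcal X$ and $s^*=\Phi^{-1}\Psi(\xi)$. By \eqref{close}, the continuous map
$$s\mapsto s^*+s-\Phi^{-1}\Psi(\lambda(g_s))$$
sends $\mathcal D$ into itself. Brouwer's theorem gives a fixed point $s$, and there $\Psi(\lambda(g_s))=\Psi(\xi)$. A constant multiple of $g_s$ has spectrum $\xi$. \qed

\section{Appendix}

We now prove Lemma \ref{poly}. Let $\varphi$ be a Busemann function on the universal cover, and let $X=\nabla\varphi$. The level sets of $\varphi$ are the unstable horospheres, and $\nabla^2\varphi=U$, extended by $UX=0$. The weak unstable leaves are uniformly smooth, so $\nabla^k\varphi$ is bounded for every $k\ge1$. We show by induction that it is bounded by a power of $1/a$, with an exponent that depends only on $k$, $n$ and $\mathbf b$. This is clear for $k\le2$.

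Let $k\ge3$ and $Z=\nabla^k\varphi$. Call a tensor \emph{of lower order} if it is a universal polynomial in the $\nabla^i\varphi$ with $1\le i<k$ and in the covariant derivatives of $\Rm$. By the Ricci identity, $\nabla^k\varphi$ and $\nabla^{k+1}\varphi$ are symmetric up to terms of lower order. Differentiating $|\nabla\varphi|^2=1$ first $k-1$ times and then $k$ times, we find that
$$Z(X,\cdot,\dots,\cdot)\qquad\text{and}\qquad\nabla_XZ+\sum_{i=1}^kZ(\cdot,\dots,U\cdot,\dots,\cdot)$$
are of lower order. In the $i$-th term of the sum, $U$ acts on the $i$-th argument. By induction, both tensors are bounded by a power $\Theta$ of $1/a$.

Take the inner product of the second tensor with $Z$. Each term of the sum contributes a nonnegative amount, and the first contributes at least $a(|Z|^2-|Z(X,\cdot,\dots,\cdot)|^2)$. Hence
$$\tfrac12X|Z|^2\le-a|Z|^2+a\Theta^2+\Theta|Z| .$$
When $|Z|\ge2\Theta/a$, the right side is at most $-a|Z|^2/4$. If this happened at some point, $|Z|$ would grow exponentially along the backward orbit, which contradicts its boundedness. So $|Z|\le2\Theta/a$, and the induction is complete.

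By the Gauss formula and the Gauss equation, the derivatives along a horosphere of $U$ and of the intrinsic curvature tensor are universal polynomials in the $\nabla^i\varphi$ and the $\nabla^i\Rm$. This proves the first assertion.

The curvature of a horosphere is bounded in terms of $b$, so its conjugate radius is bounded below. Along a unit speed geodesic of the horosphere, let $e(t)$ be the ambient distance to the initial point. The ambient acceleration is at most $b$, and the ambient curvature is nonpositive, so $(e^2/2)''\ge1-be>0$ for $0\le t<1/b$. Therefore the horosphere has no geodesic loop shorter than $1/b$, and its injectivity radius is bounded below. \qed

\end{document}
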